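\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\inte}{\operatorname{int}}

\begin{document}

\title[Convex Type IIb mean curvature flow]{On the asymptotic solitons of convex Type IIb mean curvature flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper we describe the long time behavior of the mean curvature flow of an arbitrary noncompact convex hypersurface. We assume no symmetry, growth rate, curvature bound or noncollapsing. The behavior is governed by the codimension $k$ of the asymptotic cone. We first prove that the flow collapses at its tip exactly when $k=1$. For $k\ge2$ every limit at the tip, along any sequence of times, is a noncollapsed translating soliton, and for $k=2$ the limit is unique. We also compute the position of the flow to leading order from the initial data. For $k=1$ it is given by an eikonal equation. In $\R^3$, a convex surface whose asymptotic cone is a ray converges to the bowl soliton after rescaling, while a sector produces $\Delta$-wings at the corners of the eikonal front.
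\end{abstract}

\maketitle

\section{introduction}

Let $K\subset\R^{n+1}$ be a closed convex set with nonempty interior, and let $M_t=\partial K_t$, $0\le t<T^*$, be the maximal convex solution of
\begin{equation}\label{mcf}
\frac{\partial X}{\partial t}=-H\mathbf n,\qquad K_0=K,
\end{equation}
where $\mathbf n$ is the outer unit normal. It is the limit of the flows of $K\cap B_R$ as $R\to\infty$, and it is smooth for $t>0$. For its uniqueness see \cite{DS,BLL}, or compare with dilates using \cite{Wh}. If $K$ is compact, it shrinks to a round point by Huisken \cite{Hu} and Gage and Hamilton \cite{GH}. Lines split off. So we assume throughout that \emph{$K$ is noncompact and contains no line}, and we ask what replaces the round point.

\begin{defn}
A solution with $T^*=\infty$ is of Type III if $t|A|^2$ is bounded, and of Type IIb otherwise.
\end{defn}

Ecker and Huisken \cite{EH1} showed that Lipschitz entire graphs are of Type III. They converge to self-expanders if they have a tangent cone at infinity \cite{EH1,St}. Cheng \cite{Ch} proved that rotationally symmetric convex graphs with $u'(r)\ge cr^\epsilon$ are of Type IIb. For Type IIb flows with bounded curvature on each time slice, which are convex or else mean convex and noncollapsed, he obtained a translating soliton as a limit along Hamilton's special choice of points and times. This does not say which soliton appears, or what happens at other times.

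Isenberg, Wu and Zhang \cite{IWZ} constructed rotationally symmetric examples with precise curvature rates, which converge to the bowl soliton. Convex curves in a strip converge to the grim reaper by Choi, Choi and Daskalopoulos \cite{CCD}. Stability theorems for perturbations of a given translator are in \cite{CSS,P}.

There are many possible limits. In $\R^3$ the nonflat convex translators are the bowl, the grim reaper plane and the one-parameter family of $\Delta$-wings, by \cite{W,SX,BLT1,HIMW}. The last two types are collapsed and lie in slabs. In higher dimensions there are also noncollapsed flying wings \cite{W,HIMW,BL}. We show that the choice between collapsing and noncollapsing is made by a single integer. Put
$$\cC=\lim_{\lambda\to\infty}\lambda^{-1}K=\{e:K+e\subset K\},\qquad L=\operatorname{span}\cC,\qquad k=n+1-\dim L .$$
If $k=0$, then $M_0$ is a Lipschitz graph and \cite{EH1,St} apply. So let $k\ge1$. For $y\in L$ let $K^y=\{z\in L^\perp:y+z\in K\}$, a compact convex set. When $k=1$ it is an interval, whose length $w(y)$ we call the \emph{thickness}.

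Fix any unit vector $\nu\in L$ with $\nu\cdot e<0$ for all $e\in\cC\setminus\{0\}$. The \emph{tip} $X(t)$ is the point of $M_t$ with outer normal $\nu$. Let $H(t)$ be the mean curvature there, $h(t)=-X(t)\cdot\nu$ its height, and $x(t)$ its projection to $L$. For the graph of a proper convex function one may take the lowest point. Consider the rescaled flows
\begin{equation}\label{resc}
M^t_s=H(t)\big(M_{t+sH(t)^{-2}}-X(t)\big).
\end{equation}
A \emph{limit flow} is a locally smooth limit of \eqref{resc} along a sequence $t_j\to T^*$. We call two flows $\eta$-close if on $B_{1/\eta}\times[-1/\eta,0]$ one is a normal graph over the other with $C^{[1/\eta]}$ norm less than $\eta$.

\begin{thm}\label{main}
Let $k\ge1$. Then $tH(t)^2\to\infty$ as $t\to T^*$, and every sequence $t_j\to T^*$ has a subsequence which yields a limit flow.

\noindent(A) If $k=1$, then $T^*=\infty$, and every limit flow sweeps out a slab parallel to $L$, of width $\lim H(t_j)\,w(x(t_j))$. For each $\eta>0$, the flow \eqref{resc} is $\eta$-close to a translating soliton in a slab for all $t$ outside a set of density zero.

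\noindent(B) If $k\ge2$, then every limit flow is a noncollapsed translating soliton. If $k=2$, then \eqref{resc} converges as $t\to T^*$ to the product of $L\cap\nu^\perp$ with the two-dimensional bowl soliton of velocity $-\nu$.
\end{thm}

\begin{rem}
(1) In (B) the noncollapsing is created by the flow. For instance, the graph of $x_1^2+x_2^4$ satisfies the Andrews condition for no $\delta>0$. The initial surface may even lie in a slab.

(2) Part (B) includes the flows which disappear in finite time.

(3) For $k\ge3$, and for $k=1$ with $n\ge3$, we determine the class of the limit flows but do not single out one member of it.
\end{rem}

Next we locate the flow. For $y\in L$ let $\overline T(y)$ be the supremum of the times at which $K_t$ meets $y+L^\perp$. Let $\Omega\subset L$ be the interior of the projection of $K$. Set $\overline T=\tau=0$ outside $\Omega$, and for $y\in\Omega$ define
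\begin{equation}\label{tau}
\tau(y)=\begin{cases}
\dfrac1\pi\inf\Big\{\displaystyle\int_\Gamma w\,ds:\ \Gamma\text{ joins $y$ to }\partial\Omega\Big\},&k=1,\\[8pt]
\dfrac1{2\pi}\operatorname{Area}(K^y),&k=2,\\[8pt]
\text{the extinction time of $K^y$ under the flow in }\R^k,&k\ge3.
\end{cases}
\end{equation}
We say that $y\to\infty$ \emph{inside} $\cC$ if $y/|y|$ stays in a compact subset of the interior of $\cC$ in $L$.

\begin{thm}\label{law}
Let $k\ge1$. Then $\overline T(y)/\tau(y)\to1$ as $y\to\infty$ inside $\cC$. If $T^*=\infty$ and $h_0(t)=\inf\{-y\cdot\nu:\tau(y)\ge t\}$, then for each $\epsilon\in(0,1)$ and all large $t$,
\begin{equation}\label{height}
(1-\epsilon)\,h_0((1-\epsilon)t)\le h(t)\le(1+\epsilon)\,h_0((1+\epsilon)t).
\end{equation}
If moreover $h_0(st)/h_0(t)\to s^\gamma$ for every $s>0$, then $H(t)\sim\gamma h_0(t)/t$ and every limit flow is a translating soliton.
\end{thm}

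For surfaces the description is explicit.

\begin{cor}\label{R3}
Let $K\subset\R^3$ and $T^*=\infty$.

\noindent(1) If $\cC$ is a ray, then \eqref{resc} converges to the bowl soliton, and the cross-section of $K$ at the height of the tip has area $(2\pi+o(1))t$.

\noindent(2) Let $\cC$ be a planar sector. Suppose that $w(y)/\dist(y,\partial\cC)^\kappa$ tends to a positive constant as $y\to\infty$ inside $\cC$, for some $\kappa\in[0,1)$. Then \eqref{resc} converges to the $\Delta$-wing with asymptotic cone $\cC$. In particular, if $K$ lies in a slab, then $M_t-X(t)$ converges to a $\Delta$-wing without rescaling.
\end{cor}

Part (2) is a special case of Theorem \ref{wing}, which needs no assumption on $w$. Table 1 is the counterpart, without rotational symmetry, of the table in \cite{Ch}. In it $S$ is the area of $\{|x_1|^\alpha+|x_2|^\beta\le1\}$. In each row $H(t)$ is asymptotic to the derivative of the stated height.

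\begin{table}[ht]
\caption{The flow of the graph of $|x_1|^\alpha+|x_2|^\beta$ over $\R^2$.}
\renewcommand{\arraystretch}{1.9}
\begin{tabular}{|c|c|c|c|c|}
\hline
 & $k$ & Type & $h(t)\sim$ & Limit\\
\hline
$\alpha=\beta=1$ & $0$ & III & $h(1)\sqrt t$ & self-expander\\
\hline
$1=\alpha<\beta$ & $1$ & IIb & $\big(\frac{\pi(\beta+1)}{\sqrt2\,\beta}\,t\big)^{\beta/(\beta+1)}$ & $\Delta$-wing of width $\sqrt2\pi$\\
\hline
$1<\alpha\le\beta$ & $2$ & IIb & $\big(\frac{2\pi}{S}\,t\big)^{\alpha\beta/(\alpha+\beta)}$ & bowl soliton\\
\hline
\end{tabular}
\end{table}

Theorem \ref{main} is proved by following a collapsed region backwards to the initial time, where it forces $\cC$ to have dimension $n$. The dyadic estimate which does this is a finite time version of Wang's slab argument \cite{W}. We then apply the classification of noncollapsed ancient flows \cite{BC,DH,BL}. Theorem \ref{law} comes from the first variation of volume and the continuity of curvature measures of convex sets. For eternal solutions in a slab of constant width, the large scale motion was found by Bourni, Langford and Tinaglia \cite{BLT2}.

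The paper is arranged in the following way. Sections \ref{s2} and \ref{s3} contain the proofs of Theorems \ref{main} and \ref{law}. In section \ref{s4} we identify the collapsed limits in $\R^3$ and deduce Corollary \ref{R3} and Table 1. The appendix treats the equality case of Hamilton's Harnack inequality without curvature bounds.

\section{Proof of Theorem \ref{main}}\label{s2}

We take $0\in\inte K$, and we write $c$ and $C$ for positive constants. The arrival time is $T(X)=\sup\{t:X\in K_t\}$. Thus $K_t=\{T\ge t\}$, and $DT=-\mathbf n/H$ on $M_t$. We first recall the known facts that we need.

\begin{thm}\label{facts}
The following hold for convex solutions of \eqref{mcf}.

\noindent(i) {\rm\cite{Ha}, \cite[\S3]{BLL}} The function $\sqrt T$ is concave. The arrival time of an ancient solution is concave.

\noindent(ii) {\rm\cite{EH2}, \cite[\S2]{BLL}} If $B_1(0)\subset K_t$ and $t\ge2$, then the curvature and each of its derivatives are bounded on $B_R(0)\times[t-1,t]$ in terms of $n$ and $R$.

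\noindent(iii) By the strong maximum principle, a solution either bounds a half-space or a slab, or is the product of a Euclidean space with a locally uniformly convex solution.

\noindent(iv) {\rm\cite{W}, \cite[\S2]{BLL}} The slice by an affine subspace which meets $\inte K_t$ moves inwards with speed at least its own mean curvature.
\end{thm}

By (ii), convex flows whose initial times tend to $-\infty$, and which enclose a fixed ball at time $0$, subconverge smoothly for as long as the limit bodies have interior.

\begin{thm}\label{ancient}
Let $N$ be a nonflat convex ancient solution in $\R^{n+1}$.

\noindent(i) {\rm\cite{W,BLL,BN}} Either $N$ sweeps out a slab, or $N$ is noncollapsed and its blow-down is a shrinking cylinder $\R^j\times S^{n-j}$ with $0\le j\le n-1$.

\noindent(ii) {\rm\cite{BC,BL}} In the second case $N$ is the product of a Euclidean space with a shrinking sphere, an ancient oval, a bowl soliton or a flying wing translator. In $\R^3$ the only such $N$ which is noncompact and contains no line is the bowl.

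\noindent(iii) {\rm\cite{DH}} If $n\ge3$ and $N$ is noncollapsed and splits off no line, then the asymptotic cone of each time slice has dimension at most $n-2$.
\end{thm}

By Theorem \ref{facts}(i), every $K_t$ has asymptotic cone $\cC$. So $M_t$ is locally uniformly convex and the tip is well defined. Moreover $h(t)=\min_{K_t}(-X\cdot\nu)$ is a convex function of $\sqrt t$, and $h'=H$. The choice of $\nu$ gives $|X|\le C(1+|X\cdot\nu|)$ on $K$. Hence $\sqrt t\,H(t)$ is nondecreasing, and
\begin{equation}\label{harnack}
h(t)-h(0)\le2tH(t),\qquad |X(t)|\le C\big(1+tH(t)\big).
\end{equation}

\begin{lem}\label{compact}
We have $tH(t)^2\to\infty$ as $t\to T^*$. Every sequence $t_j\to T^*$ has a subsequence along which \eqref{resc} converges to a nonflat convex ancient solution, whose body at time $0$ contains $\cC$.
\end{lem}

\begin{proof}
Let $r=r(t)$ be the largest number such that the closed ball of radius $r/2$ about $X(t)-r\nu$ lies in $K_t$. It is finite because $\cC$ has empty interior. By convexity all smaller numbers have the same property. So Theorem \ref{facts}(ii) gives $H(t)\le C(r^{-1}+t^{-1/2})$.

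We claim that $r^2/t\to0$. If $T^*<\infty$, comparison with spheres gives $r^2\le8n(T^*-t)$. Suppose that $T^*=\infty$ and $r\ge c\sqrt t$ along a sequence. Then $|X(t)|\le Cr$ by \eqref{harnack}. So $r^{-1}K$ contains a ball of radius $1/2$ at bounded distance from the origin. This is impossible, since $r^{-1}K\to\cC$.

Now rescale about $(X(t_j),t_j)$ by the factor $1/r(t_j)$. A subsequence converges to a convex ancient solution. At time $0$ its body has outer normal $\nu$ at the origin and contains $\cC$, so it is not a slab. Its boundary touches $\overline B_{1/2}(-\nu)$, so it is not a half-space. Its mean curvature is therefore positive. Thus $H(t_j)r(t_j)$ has a finite positive limit, and the lemma follows.
\end{proof}

The next lemma says that a region which has been thin for a long time was thin, and very wide, from the start.

\begin{lem}\label{thin}
For each $\Lambda\ge2$ there is $A=A(n,\Lambda)$ with the following property. Let $K_t\subset\R^n\times\R$, $0\le t\le t_1$, be a convex solution with $B_1(0)\subset K_{t_1}$. Let $\ell(s)$ be the length of the chord $K_{t_1-s}\cap(\{0\}\times\R)$. If $\ell(s_0)\le\Lambda$ for some $s_0\in[A^2,t_1]$, then
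$$\ell(t_1)\le\ell(s_0)+A/\sqrt{s_0},$$
and the projection of $K_0$ to $\R^n$ contains the ball of radius $t_1/A$ about $0$.
\end{lem}

\begin{proof}
Constants depend only on $n$ and $\Lambda$. The function $\ell$ is continuous and nondecreasing. Let $s_1\in[s_0,t_1]$ be the largest number with $\ell(s_1)\le2\Lambda$.

\emph{Step 1. For $s\le s_1$ the projection of $K_{t_1-s}$ contains $B_{cs}(0)$.}
We may assume that the projection has a boundary. Let $Re_1$ be its boundary point nearest to $0$, so that the projection lies in $\{x_1\le R\}$. The length of the vertical chords is a nonnegative concave function on $B_R(0)$, so it is at most $4\Lambda$ there.

For $t\in[t_1-s,t_1]$ let $a(t)$ be the area of the part of $K_t$ in the vertical half-plane $\{(x_1e_1,z):x_1\ge0\}$. Then $a(t_1-s)\le4\Lambda R$. The tangent lines at the two ends of the chord over $0$ miss the open unit disc, so their slopes are at most $2\Lambda$. Hence the boundary arc between these ends turns through an angle of at least $\pi-2\arctan2\Lambda$. By Theorem \ref{facts}(iv), $a'\le-c$. Thus $R\ge cs$.

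\emph{Step 2. If $A$ is large, then $\ell(s)-\ell(s/2)\le C/\sqrt s$ for $s_0\le s\le s_1$.}
Put $t_0=t_1-s$ and $R=cs/2$. We may assume $R\ge4\sqrt s$. For $t\in[t_0,t_0+s/2]$ the upper boundary of $K_t$ over $B_R(0)$ is the graph of a concave function $g(\cdot,t)$. It satisfies $g_t=a^{ij}g_{ij}$ with $0<(a^{ij})\le I$.

Let $b$ be an affine function with $b\ge g(\cdot,t_0)$ and $b(0)=g(0,t_0)$. Let $\underline g$ describe the lower boundary of $K_{t_0}$. The function $b-\underline g$ is concave and nonnegative on $B_R(0)$, and is at most $2\Lambda$ at $0$. So it is at most $4\Lambda$. Since $g\ge\underline g$, and since $b-g(\cdot,t_0)$ is convex and vanishes at $0$, we get
$$g(x,t)\ge b(x)-4\Lambda,\qquad g(x,t_0)\ge b(x)-4\Lambda|x|/R .$$
The function
$$b(x)-\frac{4\Lambda}{R}\Big(\sqrt s+\frac{|x|^2+2n(t-t_0)}{\sqrt s}\Big)$$
is a subsolution for $\partial_t-a^{ij}\partial_{ij}$. It lies below $g$ for $t=t_0$ and for $|x|=R/2$. The maximum principle gives $g(0,t_0)-g(0,t_0+s/2)\le C\sqrt s/R\le C/\sqrt s$. The lower boundary is treated in the same way.

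Now sum Step 2 over $s=s_1,s_1/2,\dots$ as long as $s\ge s_0$. For $A$ large we obtain $\ell(s_1)\le\ell(s_0)+A/\sqrt{s_0}<2\Lambda$. Hence $s_1=t_1$, and Step 1 finishes the proof.
\end{proof}

\begin{lem}\label{dichotomy}
A limit flow sweeps out a slab if and only if $k=1$. In that case the slab is parallel to $L$ and has width $\lim H(t_j)w(x(t_j))$. Moreover $T^*=\infty$, and
\begin{equation}\label{doubling}
H(4t)\le CH(t)\quad\text{for large }t.
\end{equation}
\end{lem}

\begin{proof}
Write $H_j=H(t_j)$. Suppose that the limit flow $N$ sweeps out a slab of width $W$, and call the normal direction of the slab vertical. Choose a closed ball in the interior of the body of $N_0$. Let $Y_j$ be the points corresponding to its center, so that $|Y_j-X(t_j)|\le C/H_j$. The vertical chord of $N_{-s_0}$ through the center has length at most $W$, and this length tends to $W$ as $s_0\to\infty$.

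After a fixed translation and dilation we apply Lemma \ref{thin} to \eqref{resc}. Let first $j\to\infty$ and then $s_0\to\infty$. In the original scale we find:
\begin{itemize}
\item[(a)] the vertical chord of $K$ through $Y_j$ has length $(W+o(1))/H_j$;
\item[(b)] the vertical projection of $K$ contains the ball of radius $R_j=ct_jH_j$ about the projection of $Y_j$.
\end{itemize}
By Lemma \ref{compact}, $R_j\to\infty$ and $R_jH_j\to\infty$. The supporting hyperplanes at the ends of the chord in (a) have bounded slope, since they miss $B_{c/H_j}(Y_j)$. Also $|Y_j|\le CR_j$ by \eqref{harnack}. So the part of $K$ over the ball in (b) lies in $B_{CR_j}(0)$. Thus the projection of $\cC=\lim R_j^{-1}K$ contains an $n$-dimensional ball, and $k=1$.

Conversely let $k=1$. The $n$-dimensional cone $\cC$ does not fit in a solid cylinder with axis of dimension at most $n-1$. By Theorem \ref{ancient}(i) every limit flow sweeps out a slab. This slab contains $\cC$, so it is parallel to $L$. The thickness $w$ is concave and nonnegative on the ball in (b), and $|Y_j-X(t_j)|=o(R_j)$. Hence (a) gives $H_jw(x(t_j))\to W$.

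Since $\Omega\subset\{-y\cdot\nu\ge h(0)\}$, (b) also gives $t_jH_j\le C(h(t_j)-h(0))$. This holds along a subsequence of every sequence. So $th'(t)\le C(h(t)-h(0))$ for $t$ near $T^*$. If $T^*$ were finite, then $h$ and $H$ would stay bounded, contrary to Lemma \ref{compact}. Integrating the inequality and using \eqref{harnack} gives \eqref{doubling}.
\end{proof}

If $Y\in M_t$ and $Z\in K$, the concavity of $\sqrt T$ gives
\begin{equation}\label{support}
2\sqrt t\,\big(\sqrt{T(Z)}-\sqrt t\,\big)\,H(Y)\le-\mathbf n(Y)\cdot(Z-Y).
\end{equation}

\begin{lem}\label{criterion}
Let $k=1$ and $t_j\to\infty$. Suppose that
\begin{equation}\label{slow}
\lim_{\epsilon\searrow0}\ \limsup_{j\to\infty}\frac{H((1+\epsilon)t_j)}{H(t_j)}=1 .
\end{equation}
Then every limit flow along a subsequence of $t_j$ is a translating soliton.
\end{lem}

\begin{proof}
Let $N$ be the limit flow, and let $s>0$ be a time at which it exists. Its Gauss image does not depend on time (see the appendix), so there is $Y\in N_s$ with normal $\nu$. Choose points $Y_j$ of the flow at the times $t_j+sH(t_j)^{-2}=(1+o(1))t_j$ which converge to $Y$ after rescaling. Put $Z_j=X((1+\epsilon)t_j)$.

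We have $\mathbf n(Y_j)\to\nu$. Also $|Z_j-Y_j|\le Ct_jH(t_j)$ by \eqref{harnack} and \eqref{doubling}. So \eqref{support} gives
$$2t_j\big(\sqrt{1+\epsilon}-1\big)H(t_j)H_N(Y)\le h((1+\epsilon)t_j)-h(t_j)+o\big(t_jH(t_j)\big).$$
Since $\sqrt tH(t)$ is nondecreasing,
$$h((1+\epsilon)t_j)-h(t_j)\le2t_j\sqrt{1+\epsilon}\,\big(\sqrt{1+\epsilon}-1\big)H((1+\epsilon)t_j).$$
Let $j\to\infty$ and then $\epsilon\to0$. We obtain $H_N(Y)\le1$, and $1$ is the mean curvature of $N_0$ at the normal $\nu$. Now Theorem \ref{rigid} applies.
\end{proof}

\textbf{Proof of Theorem \ref{main}.} The first assertion is Lemma \ref{compact}.

(A) By Lemma \ref{dichotomy} only the density statement remains. Let $E$ be the set of times at which \eqref{resc} is not $\eta$-close to a translator in a slab. If $E$ does not have density zero, there are $\beta>0$ and $T_j\to\infty$ with $|E\cap[T_j,2T_j]|\ge\beta T_j$.

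The functions $s\mapsto\sqrt s\,H(sT_j)/H(T_j)$ on $[1,4]$ are nondecreasing, and by \eqref{doubling} they take values in $[1,C]$. A subsequence converges pointwise to a monotone function $f$. The set of $s\in[1,2]$ with $sT_j\in E$ for infinitely many $j$ has measure at least $\beta$. So it contains a continuity point $s$ of $f$. The times $t_j=sT_j$ satisfy \eqref{slow}, and Lemma \ref{criterion} contradicts the definition of $E$.

(B) By Lemma \ref{dichotomy} and Theorem \ref{ancient}(i), a limit flow $N$ is noncollapsed. The body of $N_0$ contains $\cC$ and lies in $\{X\cdot\nu\le0\}$. So its asymptotic cone is not a linear subspace. This excludes spheres and ovals in Theorem \ref{ancient}(ii), and $N$ is a translator.

Let $k=2$, and write $N=\R^{n-m}\times N'$, where $N'\subset\R^{m+1}$ contains no line. The asymptotic cone of $N'$ has dimension at least $m-1$. Theorem \ref{ancient}(iii) gives $m\le2$. Since the grim reaper is collapsed, $m=2$ and $N'$ is a bowl. The asymptotic cone of $N$ is then the product of $\R^{n-2}$ with a ray. It contains $\cC$, so it spans $L$. As $\nu\in L$ is normal to the factor $\R^{n-2}$, this factor is $L\cap\nu^\perp$ and the ray points along $-\nu$. Thus the origin is the tip of the bowl, whose speed is $1$. The limit is the same for all sequences. $\Box$

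\section{Proof of Theorem \ref{law}}\label{s3}

We recall some facts from \cite[Chapter 4]{Sch}. Let $B\subset\R^{n+1}$ be compact and convex, with nearest point map $p_B$, and let $\phi$ be continuous. The integral of $\phi\circ p_B$ over $\{0<\dist(\cdot,B)\le\rho\}$ is a polynomial in $\rho$. Let $\Phi(B,\phi)$ be twice the coefficient of $\rho^2$. Then $\Phi(B,\cdot)$ is a positive measure. It is determined locally by $B$, and is weakly continuous under Hausdorff convergence. Its mass is $2\pi V_{n-1}(B)$, where the $V_i$ are the intrinsic volumes. These are monotone under inclusion. From the definition,
\begin{equation}\label{Phi}
\Phi(B,\phi)=\int_{\partial B}\phi H,\qquad\Phi(E\times\{0\},\phi)=\pi\int_{\partial E}\phi\,d\mathcal H^{n-1},
\end{equation}
if $\partial B$ is smooth and $E\subset\R^n$ has nonempty interior.

The first lemma handles $k\ge2$. It is essential that its constant does not depend on the shape of $\Sigma$.

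\begin{lem}\label{product}
Let $k\ge2$, and let $\Sigma\subset\R^k$ be a compact convex body with extinction time $\tau$. Let $Q\subset\R^{n+1-k}$ be a cube of side $R\ge\diam\Sigma$. Then the extinction time of $P=Q\times\Sigma$ is at least $\big(1-C(n)(\diam\Sigma/R)^{1/k}\big)\tau$.
\end{lem}

\begin{proof}
Put $m=n+1-k$ and $\delta=\diam\Sigma/R$. By comparison $P_t\subset Q\times\Sigma_t$. By John's theorem $V_i$ is comparable to the product of the $i$ longest axes of the John ellipsoid. So $V_{i+1}(\Sigma_t)\le C\delta R\,V_i(\Sigma_t)$. Therefore
\begin{align*}
-\frac d{dt}|P_t|=2\pi V_{n-1}(P_t)&\le2\pi\sum_{i=0}^2\binom miR^{m-i}V_{k-2+i}(\Sigma_t)\\
&\le(1+C\delta)R^m\,2\pi V_{k-2}(\Sigma_t)=-(1+C\delta)R^m\frac d{dt}|\Sigma_t| .
\end{align*}
Hence $|P_t|\ge R^m(|\Sigma_t|-C\delta|\Sigma|)$. By Theorem \ref{facts}(i), $\Sigma_t$ contains a copy of $\Sigma$ scaled by $1-\sqrt{t/\tau}$. At the extinction time $t$ of $P$ we get $(1-\sqrt{t/\tau})^k\le C\delta$.
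\end{proof}

\begin{rem}
The same scaled copy and the identity $|\Sigma|=2\pi\int_0^\tau V_{k-2}(\Sigma_t)\,dt$ show that $\tau$ is comparable to $V_k(\Sigma)/V_{k-2}(\Sigma)$. So for $k\ge3$, up to dimensional constants, $\tau(y)$ is the product of the two shortest axes of the John ellipsoid of $K^y$.
\end{rem}

Now let $k=1$. Identify $L$ with $\R^n$, put $w=0$ outside $\Omega$, and fix $e\in\inte\cC$. Let $\cC^*=\{p\in L:p\cdot v\ge0\text{ for all }v\in\cC\}$. For $\lambda_j\to\infty$ define
$$t_j=\lambda_jw(\lambda_je),\qquad w_j(y)=\frac{w(\lambda_jy)}{w(\lambda_je)},\qquad\theta_j(y)=\frac{\overline T(\lambda_jy)}{t_j},\qquad\tau_j(y)=\frac{\tau(\lambda_jy)}{t_j}.$$
The functions $w_j$ and $\sqrt{\theta_j}$ are concave and positive on $\Omega_j=\lambda_j^{-1}\Omega$. These domains contain $\cC$ and converge to it. All three of $w_j,\theta_j,\tau_j$ are nondecreasing in the directions of $\cC$. Since $w_j(e)=1$, concavity gives $w_j(y)\le C(1+|y|)$. So after passing to a subsequence, $w_j\to w_\infty>0$ locally uniformly in $\inte\cC$. Define
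\begin{equation}\label{theta}
\theta(y)=\frac1\pi\inf\Big\{\int_\Gamma w_\infty\,ds:\ \Gamma\text{ joins $y$ to }\partial\cC\Big\}\quad\text{in }\inte\cC,
\end{equation}
and $\theta=0$ elsewhere. This function is locally Lipschitz. It is unbounded, because $w_\infty\ge1$ on $e+\cC$.

\begin{thm}\label{eikonal}
Both $\theta_j$ and $\tau_j$ converge to $\theta$ locally uniformly in $\inte\cC$. Moreover $\pi|D\theta|=w_\infty$ almost everywhere in $\cC$, and $\{\theta_j\ge s\}\to\{\theta\ge s\}$ in the local Hausdorff sense for each $s>0$.
\end{thm}

\begin{proof}
\emph{Step 1. The limit equation.}
Let $\phi\in C_c(\R^n)$ be nonnegative, and regard it as a function on $\R^{n+1}$. Since $h(t)\to\infty$, the hypersurfaces $M_t$ foliate $\inte K$. The coarea formula, with $|DT|=1/H$, gives after scaling
\begin{equation}\label{volume}
\int\phi\,w_j\,dy=\int_0^\infty\Phi\big(\lambda_j^{-1}K_{st_j},\phi\big)\,ds .
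\end{equation}
Here we may truncate the sets by a cylinder containing the support of $\phi$. The integrand on the right is bounded independently of $j$ and $s$. The set $\lambda_j^{-1}K_{st_j}$ projects onto $\{\theta_j\ge s\}$, and its vertical extent over compact sets tends to zero.

Suppose that $\theta_j(e)\to\infty$ along a subsequence. By concavity $\{\theta_j\ge s\}\to\cC$ for every $s$. By \eqref{Phi} the integrand in \eqref{volume} tends to $\pi\int_{\partial\cC}\phi$, which is positive for a suitable $\phi$. Then Fatou's lemma contradicts the boundedness of the left side.

So $\theta_j(e)$ is bounded, and by concavity $\theta_j$ is locally uniformly bounded on $\R^n$. Let $u$ be a subsequential limit in $\inte\cC$, extended by zero. Since $\sqrt{\theta_j}$ is concave, $\{\theta_j\ge s\}$ converges to the closure of $\{u>s\}$ if $0<s<\sup u$. It leaves every compact set if $s>\sup u$. By \eqref{Phi} and dominated convergence,
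$$\int_{\cC}\phi\,w_\infty\,dy=\pi\int_0^\infty\int_{\partial\{u>s\}}\phi\,d\mathcal H^{n-1}ds .$$
By the coarea formula for functions of bounded variation, $\pi|Du|=w_\infty1_{\cC}\,dy$ as measures on all of $\R^n$. Thus $u$ is locally Lipschitz, tends to zero at $\partial\cC$, and satisfies $\pi|Du|=w_\infty$ almost everywhere in $\cC$. In particular $u\le\theta$. Also $u>0$ in $\inte\cC$, because $\sqrt u$ is concave there and not identically zero.

\emph{Step 2. We have $u\ge\theta$.}
Let $\mu>1$ and $y_0\in\cC$. The set $G=\cC\cap(y_0-\cC^*)$ is compact. Suppose that $\theta-\mu u$ has a positive maximum on $G$, at a point $y$. Then $y\in\inte\cC$. Take a limit $p$ of gradients of $u$ at points tending to $y$ at which the equation holds. Then $\pi|p|=w_\infty(y)$, and $p\in\cC^*$ by monotonicity. So $y_\rho=y-\rho p/|p|$ lies in $G$ for small $\rho>0$. The concavity of $\sqrt u$ and the definition of $\theta$ give
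$$u(y_\rho)\le u(y)-\rho|p|+O(\rho^2),\qquad\theta(y_\rho)\ge\theta(y)-\rho|p|-o(\rho).$$
This contradicts maximality. So $\theta\le\mu u$, and letting $\mu\to1$ gives $u=\theta$.

\emph{Step 3. We have $\tau_j\to\theta$.}
Let $y\in\inte\cC$, and let $\Pi$ be the nearest point projection onto $y-\cC^*$. It is $1$-Lipschitz and fixes $y$, and $y'-\Pi y'\in\cC$ for all $y'$. So $\Pi$ does not increase $w_j$, and it preserves the complement of $\Omega_j$. Hence the paths defining $\tau_j(y)$ may be taken in $\overline{\Omega_j}\cap(y-\cC^*)$, which lies in a fixed ball.

Stop such a path when it first comes within distance $\delta$ of $\partial\cC$. Up to that point $w_j/w_\infty\to1$ uniformly. So $\liminf\tau_j(y)\ge\theta(y)-C\delta$. Conversely, stop an almost optimal path for $\theta(y)$ in the same way, and join it to $\partial\Omega_j$ by a segment of length at most $2\delta$. This gives $\limsup\tau_j(y)\le\theta(y)$. The convergence is locally uniform, since the $\tau_j$ are locally uniformly Lipschitz.
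\end{proof}

\textbf{Proof of Theorem \ref{law}.} Let $y_j\to\infty$ inside $\cC$. If $k=1$, apply Theorem \ref{eikonal} with $\lambda_j=|y_j|$. Every subsequence then has a further subsequence along which $\overline T(y_j)/\tau(y_j)\to1$.

Let $k\ge2$. A planar convex domain loses area at the rate $2\pi$ \cite{GH}, so in all cases $\tau(y)$ is the extinction time of $K^y$. Theorem \ref{facts}(iv) gives $\overline T\le\tau$. For the converse fix $\delta\in(0,1)$. The set $(1-\delta)y_j+\cC$ contains a cube $Q_j\subset L$ with center $y_j$ and side $c\delta|y_j|$. Since $K\supset(1-\delta)K+\cC$, we have
$$K\supset Q_j\times(1-\delta)K^{y_j}.$$
Also $\diam K^{y_j}=o(|y_j|)$, because $\cC\subset L$. By symmetry and convexity, the flow of this product meets $y_j+L^\perp$ until it becomes extinct. Lemma \ref{product} gives $\overline T(y_j)\ge(1-o(1))(1-\delta)^2\tau(y_j)$. Let $\delta\to0$.

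To prove \eqref{height}, note that $h(t)=\inf\{-y\cdot\nu:\overline T(y)\ge t\}$. Both $\overline T$ and $\tau$ are locally bounded and nondecreasing in the directions of $\cC$. Fix $e$ in the interior of $\cC$ in $L$. If $y\in\Omega$ tends to infinity, then $\dist(y,\cC)=o(|y|)$, so $y+\delta|y|e$ tends to infinity inside $\cC$. Replacing $y$ by this point decreases neither function, and multiplies $-y\cdot\nu$ by at most $1+C\delta$. Apply this to almost minimizing points for $h$ and for $h_0$. The first part of the theorem then gives \eqref{height}.

Under the last hypothesis $h\sim h_0$, so $h(st)/h(t)\to s^\gamma$. These functions are convex in $\sqrt s$, so their derivatives converge as well. Thus $tH(st)/h(t)\to\gamma s^{\gamma-1}$. Here $\gamma>0$, because $h(t)/\sqrt t\to\infty$ by Lemma \ref{compact}. Hence \eqref{slow} holds for every sequence. Lemma \ref{criterion} and Theorem \ref{main}(B) complete the proof. $\Box$

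\section{Proof of Corollary \ref{R3} and Table 1}\label{s4}

Let $n=2$. We use the following from \cite{SX,HIMW}. A nonflat convex translator which sweeps out a slab of width $W$ is a grim reaper plane or a $\Delta$-wing. A $\Delta$-wing is locally uniformly convex, and is determined up to translation by its slab and its velocity $v$. Its two ends are asymptotic to tilted grim reapers of the same width. So its unit normals parallel to the slab fill the open arc $\{\nu':-v\cdot\nu'>\pi/W\}$. Since $H=-v\cdot\nu'$, the corresponding vectors $-\nu'/H$ fill the open chord
\begin{equation}\label{chord}
\{p:\ p\cdot v=1,\ |p|<W/\pi\}.
\end{equation}
In particular, a $\Delta$-wing is determined up to translation and scaling by its asymptotic cone.

Let $k=1$ and $t_j\to\infty$. Define $\lambda_j$ by $\lambda_jw(\lambda_je)=t_j$. Pass to a subsequence for which Theorem \ref{eikonal} holds and a limit flow $N$ exists. The convex set $F=\{\theta\ge1\}\subset\inte\cC$ is the limiting front. The points $x(t_j)/\lambda_j$ minimize $-y\cdot\nu$ on $\{\theta_j\ge1\}$. So we may assume that they converge to a point $y$ which minimizes it on $F$, and $\theta(y)=1$.

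Let $\partial\theta(y)$ be the superdifferential of $\theta$ at $y$. Since $\sqrt\theta$ is concave, it has empty interior at all but countably many points of $\inte\cC$.

\begin{thm}\label{wing}
Suppose that $\partial\theta(y)$ has empty interior. If $\nu$ lies in the interior of the normal cone of $F$ at $y$, then $N$ is the $\Delta$-wing whose asymptotic cone is the tangent cone of $F$ at $y$. Otherwise $N$ is a grim reaper plane.
\end{thm}

\begin{proof}
The set $\partial\theta(y)$ is the convex hull of the limits of gradients. These lie in the pointed cone $\cC^*$ and on the circle of radius $w_\infty(y)/\pi$. So $\partial\theta(y)$ is a point of this circle, or a chord whose line misses the origin. The normal cone of $F$ at $y$ is generated by $-\partial\theta(y)$.

Let $W$ be the width of the slab of $N$. By Lemma \ref{dichotomy},
$$H(t_j)\,t_j/\lambda_j=H(t_j)w(\lambda_je)\to W/w_\infty(y).$$
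Let $Y$ be a point of $N$, at any time, with normal $\nu'\in L$. Apply \eqref{support} at points converging to $Y$ after rescaling. For $Z$ take a point over $\lambda_jy'$ with $T(Z)=\overline T(\lambda_jy')$, where $y'\in\inte\cC$. Dividing by $\lambda_j$ and passing to the limit, we get
$$2\big(\sqrt{\theta(y')}-1\big)\frac{W}{w_\infty(y)}H_N(Y)\le-\nu'\cdot(y'-y).$$
That is,
\begin{equation}\label{incl}
-\frac{w_\infty(y)}{W}\,\frac{\nu'}{H_N(Y)}\in\partial\theta(y).
\end{equation}
The ray through $-\nu$ meets $\partial\theta(y)$ only once. So the mean curvature of $N$ at the normal $\nu$ is constant in time, and $N$ translates by Theorem \ref{rigid}.

If $N$ is a grim reaper plane, then $W=\pi$, since $H=1$ at the origin. Then \eqref{incl} with $\nu'=\nu$ gives a point on the circle. So $\nu$ is not interior to the normal cone of $F$.

If $N$ is a $\Delta$-wing, then \eqref{chord} and \eqref{incl} place a whole open chord of the circle inside $\partial\theta(y)$. So the closure of this chord is $\partial\theta(y)$. Hence the normals of $N$ in $L$, among which is $\nu$, generate the interior of the normal cone of $F$. Taking polar cones, the asymptotic cone of $N$ is the tangent cone of $F$.
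\end{proof}

\textbf{Proof of Corollary \ref{R3}.} (1) Here $k=2$ and $L\cap\nu^\perp=\{0\}$, so Theorem \ref{main}(B) gives the convergence. We have $\overline T(x(t))=t$, and Theorem \ref{law} gives the area.

(2) For every sequence, $w_\infty$ is a multiple of $\dist(\cdot,\partial\cC)^\kappa$. By \eqref{theta}, $\theta$ is a multiple of $\dist(\cdot,\partial\cC)^{1+\kappa}$. So $F$ is a translate of $\cC$, the point $y$ is its vertex, and $\partial\theta(y)$ is a chord. Theorem \ref{wing} gives the same limit for all sequences.

If $K$ lies in a slab, then $w$ is bounded. It is nondecreasing in the directions of $\cC$, so it tends to $\sup w$ as $y\to\infty$ inside $\cC$. Thus the hypothesis holds with $\kappa=0$. By Lemma \ref{dichotomy}, $H(t)$ tends to a positive constant. $\Box$

\textbf{Proof of Table 1.} Take $\nu=-e_3$. In the first row the initial surface is a cone, and its flow is self-similar. It is of Type III by \cite{EH1}. The other two rows are of Type IIb by Theorem \ref{main}.

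In the second row $\cC=\{x_2=0,\ x_3\ge|x_1|\}$, and the thickness is $w=2(x_3-|x_1|)^{1/\beta}=2(\sqrt2\dist(\cdot,\partial\cC))^{1/\beta}$. Integrating along a segment perpendicular to $\partial\cC$ gives
$$\tau=\frac{\sqrt2\,\beta}{\pi(\beta+1)}\,(x_3-|x_1|)^{1+1/\beta}.$$
Theorem \ref{law} gives $h(t)$ and $H(t)$, and Corollary \ref{R3}(2) gives the limit. Its width is $\lim2h(t)^{1/\beta}H(t)=\sqrt2\pi$.

In the third row $\cC$ is a ray, and $2\pi\tau=Sx_3^{1/\alpha+1/\beta}$. Apply Theorem \ref{law} and Corollary \ref{R3}(1). $\Box$

\section{appendix}

The following statement is due to Hamilton \cite{Ha} for solutions of bounded curvature. We give the short argument in the Gauss map parametrization, to show that no such bound is needed.

\begin{thm}\label{rigid}
Let $N_s$, $s<s^*$, be a nonflat convex ancient solution with $s^*>0$, and let $\nu$ be a normal of $N_0$. If the mean curvature at the normal $\nu$ satisfies $H(\nu,s)\le H(\nu,0)$ for all $s\in[0,s^*)$, then $N$ moves by translation.
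\end{thm}

\begin{proof}
After splitting off lines, $N$ is locally uniformly convex. Its Gauss image is the open connected set of unit vectors interior to the polar of the asymptotic cone. By the concavity of the arrival time, this set does not depend on $s$, and the support function $\sigma$ is concave in $s$. Since $\partial_s\sigma=-H$, we have $P:=\partial_sH\ge0$. By hypothesis $P(\nu,s)=0$ for $s\in[0,s^*)$.

Let $g$ be the round metric, and put $r=\nabla^2\sigma+\sigma g>0$ and $B=\nabla^2H+Hg$. Then $H=\operatorname{tr}r^{-1}$ and $\partial_sr=-B$. Differentiating twice in $s$,
$$\partial_sP=\operatorname{tr}\big(r^{-2}(\nabla^2P+Pg)\big)+2\big|r^{-1/2}Br^{-1}\big|^2 .$$
The strong maximum principle gives $P\equiv0$, and then $B\equiv0$. So $H(\nu',s)=-v\cdot\nu'$ for a fixed vector $v$, and $N$ translates with velocity $v$.
\end{proof}

\end{document}
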